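\documentclass[10pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\wt}{wt}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Ft}{\mathbf{F}_2}
\newcommand{\T}{\mathcal{T}}
\newcommand{\B}{\mathcal{B}}
\setlist[enumerate]{itemsep=0pt,parsep=0pt}

\title{Non-exactness among left-orderable groups\\ and residually finite torsion groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a finitely generated left-orderable group that is not exact, although any two of its elements have commuting powers. The group is residually finite rationally solvable and acts faithfully by $C^1$ diffeomorphisms of the interval. Its quotient by an abelian normal subgroup is a non-exact, residually finite, torsion $2$-group. The construction uses no small cancellation theory.
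\end{abstract}

\section{Introduction.}

A finitely generated group is \emph{exact} if its reduced $C^*$-algebra is exact. Equivalently, it acts amenably on a compact space, or it has Yu's property A \cite{Yu,Ozawa,BO}. This is a very weak form of amenability, which still implies the Novikov conjecture. Linear groups and hyperbolic groups are exact, and groups that are not exact are hard to find. The recent account in \cite{BCGO} lists two sources of them, Gromov's random groups \cite{Gromov} and Osajda's graphical presentations \cite{OsajdaLabel}. Both rest on small cancellation theory.

Two refinements of these constructions are the closest earlier work to ours. Osajda \cite{OsajdaRF} obtained residually finite non-exact groups, using the theorems of Agol and Wise on cubulated hyperbolic groups. These examples contain nonabelian free subgroups. Coulon and Gruber \cite{CG} obtained non-exact groups of finite exponent. These cannot be residually finite, by Zelmanov's solution of the restricted Burnside problem.

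Our motivation comes from groups acting on the line. Hyde and Lodha showed that such groups can be simple and finitely generated \cite{HL1}, or even simple and finitely presented \cite{HL2}. Their examples contain Thompson's group $F$, which is now known to be nonamenable \cite{OpenAI} and whose exactness is a well-known open problem. Since $F$ is left-orderable and has no nonabelian free subgroup, one may hope that these two features together force exactness. We show that far stronger hypotheses of this kind do not.

Recall that a group $G$ is \emph{residually finite rationally solvable} (RFRS) \cite{Agol} if it has finite index normal subgroups $G=G_0\geq G_1\geq\cdots$ with trivial intersection, such that each $G_{i+1}$ contains the kernel of a homomorphism from $G_i$ to a free abelian group.

\begin{thm}\label{thm:main}
There is a short exact sequence $1\to A\to G\to P\to 1$, with $G$ finitely generated and $A$ torsion-free abelian, such that:
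\begin{enumerate}
\item $G$ is left-orderable and RFRS, and embeds in $\mathrm{Diff}^1_+([0,1])$.
\item $P$ is residually finite, and the order of each of its elements is a power of $2$.
\item Neither $G$ nor $P$ is exact.
\end{enumerate}
\end{thm}

Every element of $G$ has a positive power in $A$. So any two elements of $G$ have commuting powers, and $G$ does not even contain a free subsemigroup on two generators. We know of no earlier non-exact group in the literature that is RFRS, and of none that is both residually finite and torsion.

The groups come from the following construction. Fix a set $S$ with $d=108$ elements. Let $\Phi$ be the free group on $S$ and let $\T$ be its Cayley tree, in which an edge labelled $s$ goes from $g$ to $gs$. All actions are left actions.

\begin{definition}\label{def:wall}
A \emph{wall system} consists of a finite $\Phi$-set $V$, a $\Phi$-invariant reflexive symmetric relation $\sim$ on $V$, and a $\Phi$-equivariant map $w$ from the edges of $\T$ to $V$. We call $w(e)$ the \emph{wall} of $e$. We say that $u,v\in V$ \emph{commute} if $u\sim v$, and we write $\st(v)=\{u\in V\mid u\sim v\}$.

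Let $A(V)$ be the right-angled Artin group on $V$ with these commutation relations, and let $W(V)$ be its quotient by the relations $v^2=1$. Suppose that a path in $\T$ from $1$ to $g$ traverses edges $e_1,\dots,e_n$ with signs $\epsilon_1,\dots,\epsilon_n$. We put
$$a(g)=w(e_1)^{\epsilon_1}\cdots w(e_n)^{\epsilon_n}\in A(V),$$
and we denote the images of $a(g)$ in $\Z^V$ and $\Ft^V$ by $c(g)$ and $\bar c(g)$. Then $a(gh)=a(g)\,(g\cdot a(h))$. In particular $a$ restricts to a homomorphism on the kernel $N(V)$ of the action of $\Phi$ on $V$. The kernels of the resulting homomorphisms from $N(V)$ to $A(V)$, $W(V)$ and $\Z^V$ are denoted by $K(V)$, $J(V)$ and $M(V)$ respectively. All three are normal in $\Phi$.
\end{definition}

\begin{definition}\label{def:cover}
Let $V$ be a wall system and let $Y\subseteq V$. The \emph{cover} $V[Y]$ is the following wall system. Its elements are the pairs $(v,x)\in V\times\Ft^V$, where $(v,x)$ and $(v,y)$ are identified if $\supp(x-y)\subseteq\st(v)$. The action is $g\cdot(v,x)=(gv,\bar c(g)+gx)$. The wall of an edge $e$ is $(w(e),\bar c(g))$, where $g$ is either endpoint of $e$. Two elements commute if they have representatives $(u,x)$ and $(v,y)$ such that either
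\begin{enumerate}[label=(\roman*)]
\item $u\sim v$ and $x=y$, or
\item for some $g\in\Phi$, the set $gY$ contains $u$, $v$ and $\supp(x-y)$.
\end{enumerate}
Let $V_0$ be the edge set of the Cayley graph of $(\Z/4)^S$, with the natural action and wall map, and with equality as the relation $\sim$. A \emph{tower} is a sequence $(V_j)_{j\geq0}$, starting with this $V_0$, in which each $V_{j+1}$ is a cover of $V_j$. Given a tower, we write $N_j=N(V_j)$, define $K_j,J_j,M_j,c_j$ similarly, and put
$$K_\infty=\bigcup_jK_j,\qquad M_\infty=\bigcap_jM_j,\qquad N_\infty=\bigcap_jN_j,\qquad G=\Phi/M_\infty,\qquad P=\Phi/N_\infty.$$
\end{definition}

\begin{thm}\label{main}
There is a computable tower such that $P$ is a torsion group, and such that $\Phi/N$ is not exact for any normal subgroup $N$ of $\Phi$ with $K_\infty\leq N\leq N_\infty$.
\end{thm}

{\bf First observations.}
The remaining assertions of Theorem \ref{thm:main} hold for all towers.

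\begin{prop}\label{first}
For every tower the following holds:
\begin{enumerate}
\item For each $j$ we have $M_{j+1}\leq M_j\leq N_{j+1}\leq N_j$, and $g^2\in N_{j+1}$ for all $g\in N_j$.
\item For each $j$ we have $K_j\leq K_{j+1}$ and $J_j\leq J_{j+1}$. Hence $K_\infty\leq M_\infty\leq N_\infty$ and $J_j\leq N_\infty$.
\item $P$ is residually a finite $2$-group, the kernel of $G\to P$ is torsion-free abelian, and $G$ is RFRS.
\item $G$ and $\Phi/K_\infty$ are left-orderable.
\item $G$ embeds in $\mathrm{Diff}^1_+([0,1])$.
\end{enumerate}
\end{prop}

\begin{proof}
{\bf Part $(1)$}. The projection $V_{j+1}\to V_j$, $(v,x)\mapsto v$, is an equivariant surjection that respects the wall maps, and so it takes $c_{j+1}$ to $c_j$. This gives $N_{j+1}\leq N_j$ and $M_{j+1}\leq M_j$. An element $g\in N_j$ acts on $V_{j+1}$ by translating the second coordinate by $\bar c_j(g)$. This gives the other two assertions.

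{\bf Part $(2)$}. Write $V=V_j$ and $V'=V_{j+1}$. The group $\Ft^V$ acts on $V'$ by translations and preserves commutation, so it acts on $A(V')$. Let $\delta_v\in\Ft^V$ be the basis vector at $v$, and put
$$\theta(v)=(v,0)\,\delta_v\in A(V')\rtimes\Ft^V.$$
If $u\sim v$, then $(u,0)\sim(v,0)$, and both of these elements are fixed by $\delta_u$ and $\delta_v$. So $\theta$ extends to a homomorphism on $A(V)$. Moreover $\theta(v^{\pm1})=(v,0)^{\pm1}\delta_v$ and $\theta(v^2)=(v,0)^2$, so $\theta$ also induces a homomorphism $W(V)\to W(V')\rtimes\Ft^V$. Multiplying out along a path gives $\theta(a(g))=a'(g)\,\bar c(g)$, where $a'$ is the map of Definition \ref{def:wall} for $V'$. Elements of $K_j$ and $J_j$ have $\bar c(g)=0$, so they lie in $N_{j+1}$. Both inclusions follow.

{\bf Part $(3)$}. Each $\Phi/N_j$ is a finite $2$-group by part $(1)$, and the maps $c_j$ embed $N_\infty/M_\infty$ in $\prod_j\Z^{V_j}$. Let $D_j=\{g\in N_j\mid c_j(g)\in2^{j+1}\Z^{V_j}\}$. This is a finite index normal subgroup of $\Phi$ contained in $N_{j+1}$. The chain $\Phi\geq N_0\geq D_0\geq D_1\geq\cdots$ has intersection $M_\infty$. Its image in $G$ is an RFRS chain, as witnessed by the abelianization map of $\Phi$, by $c_0$ on $N_0$, and by $c_{j+1}$ on $D_j$.

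{\bf Part $(4)$}. We have $M_0\leq[\Phi,\Phi]\leq N_0$, and $c_{j+1}$ embeds $M_j/M_{j+1}$ in $\Z^{V_{j+1}}$. So all factors of the series $\Phi\geq[\Phi,\Phi]\geq M_0\geq M_1\geq\cdots$ are free abelian. Hence each $Q_j=\Phi/M_j$ is left-orderable, and so is $G\leq\prod_jQ_j$. The group $M_j/K_j$ embeds in $A(V_j)$, which is left-orderable \cite{DT}. Thus $\Phi/K_j$ is left-orderable. Left-orderability passes to limits in the space of marked groups, and so it passes to $\Phi/K_\infty$.

{\bf Part $(5)$}. We use a standard smoothing method, based on a family of maps due to Yoccoz (compare \cite{FF,Navas}). Order $X=\bigsqcup_jQ_j$ first by $j$ and then by a left order on $Q_j$. The action of $G$ on $X$ is faithful and preserves the order. Each $Q_j$ is virtually abelian, since $N_j/M_j$ is abelian. So for suitable $k_j\geq1$ and $b_j>0$, the numbers
$$\lambda_x=b_j\big((j+1)k_j+|x|\big)^{-k_j}\qquad(x\in Q_j)$$
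have sum $1$ over $X$. Here $|x|$ is the word length. For $s\in S$, the ratio $\lambda_{sx}/\lambda_x$ tends to $1$ as $x$ leaves every finite subset of $X$.

Let $I_x$ be the open interval with length $\lambda_x$ and left endpoint $\sum_{y<x}\lambda_y$, and let $m_x$ be its midpoint. Define $\psi_x:\mathbf{R}\to I_x$ by $\psi_x(t)=m_x+\pi^{-1}\lambda_x\arctan(\lambda_xt)$. The maps $\psi_{gx}\psi_x^{-1}$ define a faithful action of $G$ on $\bigcup_xI_x$, which has full measure in $[0,1]$. The derivative of $s\in S$ at $\psi_x(t)$ equals $(\lambda_x^{-2}+t^2)/(\lambda_{sx}^{-2}+t^2)$. It lies between $1$ and $(\lambda_{sx}/\lambda_x)^2$, and it tends to $1$ at both ends of $I_x$. Extending it by $1$ therefore gives a positive continuous function on $[0,1]$. The primitive of this function that vanishes at $0$ is a $C^1$ diffeomorphism extending $s$.
\end{proof}

{\bf Applications of the main theorem.}
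Exactness passes to subgroups, so Theorem \ref{main} can be combined with embedding theorems. Darbinyan and Steenbock \cite[Theorem 1]{DS} proved that every countable left-orderable group embeds in a finitely generated simple left-orderable group. Bludov and Glass \cite{BG} proved that every finitely generated, recursively presented, left-orderable group embeds in a finitely presented left-orderable group. Our tower is computable, so $\Phi/K_\infty$ is recursively presented and both theorems apply to it.

\begin{cor}
Exactness fails for some finitely generated simple left-orderable group, and for some finitely presented left-orderable group.
\end{cor}

We do not obtain an example that is simple and finitely presented at once. We also do not decide whether $F$ or the groups of \cite{HL2} are exact, or whether $G$ embeds coarsely in a Hilbert space.

{\bf The method.}
We place dense graphs of large girth in the Cayley graph, which is Willett's obstruction to property A \cite{Willett}. Each graph is cut out of a finite quotient by a random set $Y$ of walls. Passing to $V[Y]$ makes these walls commute, and from then on the fundamental group of the graph has virtually abelian image. The main task is to show that this creates so few relations that the step can be repeated with the same constants.

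Walls in mod $2$ homology covers are due to Wise, and are used in \cite{AGS,OsajdaRF}. The map from walls to a right-angled Artin group comes from Haglund and Wise \cite{HW}. Lemma \ref{colour} is a variant of the Magnus expansion, and Proposition \ref{dense} uses the deletion method of Erd\H{o}s. The relation between $G$ and $P$ resembles that between the left-orderable group of Grigorchuk and Mach\`i \cite{GM} and Grigorchuk's torsion group.

\section{Preliminaries.}

For a normal subgroup $N$ of $\Phi$, the Cayley graph of $\Phi/N$ is the quotient $\T/N$. The \emph{density} of a finite nonempty graph is its number of edges divided by its number of vertices. The \emph{girth} of a graph is the length of its shortest cycle. The \emph{length} of a path is its number of edges.

The group $\Phi/N$ is exact if and only if the following holds \cite{Ozawa,BO}. For every $\epsilon>0$ there are $\rho>0$ and probability measures $\mu_x$ on $\Phi/N$, for $x\in\Phi/N$, such that $\mu_x$ is supported in the ball of radius $\rho$ about $x$, and $\|\mu_x-\mu_y\|_1\leq\epsilon$ whenever $x$ and $y$ are adjacent. We use the following form of the criterion in \cite{Willett}.

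\begin{lem}\label{girth}
If $\T/N$ contains finite subgraphs of density at least $3/2$ and arbitrarily large girth, then $\Phi/N$ is not exact.
\end{lem}

\begin{proof}
Suppose that $\rho$ and $(\mu_x)$ exist for $\epsilon=1/2$. Choose a subgraph $(X,E)$ as in the statement whose girth exceeds the cardinality of a ball of radius $\rho$. For $z\in\Phi/N$ and $t>0$, the set $\{x\in X\mid\mu_x(z)>t\}$ lies in such a ball. So it spans a forest in $(X,E)$, and this forest has at most as many edges as vertices. Integrating over $t$ and summing over $z$, we get
$$\sum_{\{x,y\}\in E}\ \sum_z\min(\mu_x(z),\mu_y(z))\leq|X|.$$
Each inner sum is at least $1-\epsilon/2=3/4$. Hence $|E|\leq\frac43|X|$, a contradiction.
\end{proof}

We also need three standard facts.

\begin{lem}\label{standard}
\begin{enumerate}
\item Let $\Gamma'\to\Gamma$ be a regular covering of connected graphs with amenable deck group, where $\Gamma$ is finite and has density at least $2$. Then $\Gamma'$ has a finite subgraph of density at least $3/2$.
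\item A binomial random variable with mean $\mu$ exceeds $2\mu$ with probability at most $e^{-\mu/3}$.
\item A nonzero polynomial in several variables over a field $k$, of degree less than $|k|$, takes a nonzero value at some point with coordinates in $k$.
\end{enumerate}
\end{lem}

For the first, take the subgraph spanned by the translates of a fundamental domain by a F\o lner set. The second is Chernoff's bound. The third follows by induction on the number of variables.

\section{The proof.}

Throughout this section we fix
$$p=\tfrac1{36},\qquad\kappa=18,\qquad\text{so that}\qquad dp=3,\qquad\kappa p=\tfrac12.$$
For a wall system $V$ we put $V^{(0)}=V$ and $V^{(j+1)}=V^{(j)}[\emptyset]$. Note that the projection $V^{(j)}\to V$ takes commuting pairs to commuting pairs. For $Y\subseteq V$, a \emph{$Y$-path} is a path in $\T$ all of whose edges have their walls in $Y$.

\subsection{Separating walls along paths.}

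Let $\B$ be a finite set of nonempty reduced words that is closed under inversion. A reduced path in $\T$ is \emph{clean} (for $\B$) if its label has no subword in $\B$. A reduced path is \emph{admissible} if it is a concatenation of two clean paths, possibly empty. Both properties are preserved by subpaths, reversal and translation by $\Phi$. We will use the following observation twice.

\begin{quote}
$(*)$ If two distinct edges lie on clean paths of length at most $r$ issuing from a common vertex, then they are the first and last edges of an admissible path of length at most $2r$.
\end{quote}

\begin{definition}
Let $R\geq1$ and $L\geq2R$ be integers. The pair $(V,\B)$ is \emph{$(R,L)$-separating} if every admissible path $e_0,e_1,\dots,e_n$ satisfies
$$w(e_0)\neq w(e_n)\ \text{ if }1\leq n\leq L,\qquad\qquad w(e_0)\not\sim w(e_n)\ \text{ if }R\leq n\leq L.$$
\end{definition}

This property persists when $\B$ is enlarged. The Cayley graph of $(\Z/4)^S$ has girth $4$, so $(V_0,\emptyset)$ is $(1,2)$-separating.

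\begin{lem}\label{separate}
Let $(V,\B)$ be $(R,L)$-separating.
\begin{enumerate}
\item The pair $(V[\emptyset],\B)$ is $(R,2L)$-separating.
\item Let $Y\subseteq V$ and $\ell\geq1$. Suppose that there is no clean $Y$-path of length $\ell$, and that $L\geq4R+4\ell$. Then $(V[Y],\B)$ is $(2R+2\ell,L)$-separating.
\end{enumerate}
\end{lem}

\begin{proof}
Let $e_0,\dots,e_n$ be an admissible path with $n\geq1$ and with walls $v_0,\dots,v_n$ in $V$. Let $O$ be the set of walls occurring an odd number of times among $v_1,\dots,v_{n-1}$. Suppose that the walls of $e_0$ and $e_n$ in a cover $V[Y]$ commute. By Definition \ref{def:cover}, one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item $v_0\sim v_n$ and $O\subseteq\st(v_0)\cup\st(v_n)$.
\item $Y\neq\emptyset$, and $O\subseteq\st(v_0)\cup\st(v_n)\cup gY$ for some $g\in\Phi$.
\end{enumerate}
Also, edges with distinct walls in $V$ have distinct walls in every cover.

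{\bf Part $(1)$}. For $n\leq L$ both conditions are inherited from $V$. Let $L<n\leq2L$ and put $i=\lfloor n/2\rfloor$. Then $R\leq i\leq n-i\leq L$. So $v_i$ differs from all the other walls of the path, and commutes with neither $v_0$ nor $v_n$. This rules out (i), while (ii) does not apply. Hence the new walls of $e_0$ and $e_n$ do not commute, and in particular they are distinct.

{\bf Part $(2)$}. Let $2R+2\ell\leq n\leq L$. Then $v_0\not\sim v_n$, which rules out (i). The walls $v_0,\dots,v_n$ are distinct, and $v_R,\dots,v_{n-R}$ commute with neither $v_0$ nor $v_n$. So (ii) would make $e_R,\dots,e_{n-R}$ a $gY$-path. This path is admissible and has length greater than $2\ell$, so it has a clean subpath of length $\ell$. Translating that subpath by $g^{-1}$ contradicts the hypothesis.
\end{proof}

\subsection{Making thin sets of walls commute.}

The induction keeps track of the following data.

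\begin{definition}
A \emph{stage} is a pair $(V,\B)$ such that:
\begin{enumerate}
\item $(V,\B)$ is $(R,L)$-separating for some $R$ and $L$.
\item The edges of any path whose label is in $\B$ have pairwise distinct walls.
\item The weight $\wt(\B)=\sum_{b\in\B}|b|\,p^{|b|}$ is less than $1/2$.
\end{enumerate}
A set $Y\subseteq V$ is \emph{thin} (for $\B$) if there is an $r\geq1$ such that at most $\kappa^r$ clean $Y$-paths of length $r$ issue from each vertex of $\T$.
\end{definition}

The pair $(V_0,\emptyset)$ is a stage. By Lemma \ref{separate}, if $(V,\B)$ is a stage then so is each $(V^{(j)},\B)$.

\begin{prop}\label{fill}
Let $(V,\B)$ be a stage and let $Y\subseteq V$ be thin. Then there are a stage $(V^*,\B^*)$, where $V^*$ is obtained from $V$ by a finite nonempty sequence of covers, and a set $Z\subseteq V^*$ of pairwise commuting walls, such that every $Y$-path issuing from $1$ is a $Z$-path.
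\end{prop}

\begin{proof}
Let $(V,\B)$ be $(R,L)$-separating and let $r$ witness that $Y$ is thin. For a positive multiple $\ell$ of $r$, let $\mathcal{C}_\ell$ be the set of labels of clean $Y$-paths of length $\ell$. It is closed under inversion. Cutting a path into pieces of length $r$ shows that at most $\kappa^\ell$ such paths issue from each vertex. Since $N(V)$ permutes these paths, $|\mathcal{C}_\ell|\leq[\Phi:N(V)]\,\kappa^\ell$. Hence
$$\wt(\mathcal{C}_\ell)\leq[\Phi:N(V)]\,\ell\,2^{-\ell}.$$
Fix $\ell$ so large that $\B^*=\B\cup\mathcal{C}_\ell$ has weight less than $1/2$.

Choose $j$ with $2^jL\geq4R+4\ell$. Put $V'=V^{(j)}$, let $Y'\subseteq V'$ be the preimage of $Y$, and put $V^*=V'[Y']$. By Lemma \ref{separate}, $(V',\B)$ is $(R,2^jL)$-separating. A path with label in $\mathcal{C}_\ell$ is clean for $\B$, so its walls in $V'$ are distinct. Thus $(V^*,\B^*)$ satisfies the second condition for a stage. The pair $(V',\B^*)$ is also $(R,2^jL)$-separating, and by the definition of $\mathcal{C}_\ell$ no $Y'$-path of length $\ell$ is clean for $\B^*$. So part $(2)$ of Lemma \ref{separate} gives the first condition.

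Finally, let $Z=\{(v,x)\in V^*\mid v\in Y',\ \supp(x)\subseteq Y'\}$. Its elements commute by (ii) of Definition \ref{def:cover}, and it contains the walls of every $Y'$-path issuing from $1$.
\end{proof}

The first kind of thin set will make $P$ a torsion group.

\begin{lem}\label{cyclic}
Let $(V,\B)$ be a stage and let $f\in\Phi$. There are $j\geq0$, $n\geq1$ and a thin set $Y\subseteq V^{(j)}$ such that the geodesic from $1$ to any power of $f^n$ is a $Y$-path.
\end{lem}

\begin{proof}
Choose $n_0\geq1$ with $f^{n_0}\in N(V)$, and put $n=2^jn_0$. As in part $(1)$ of Proposition \ref{first}, $f^n\in N(V^{(j)})$. Let $Y\subseteq V^{(j)}$ be the set of walls on the geodesic from $1$ to $f^n$. The geodesic from $1$ to a power of $f^n$ is covered by translates of this geodesic by powers of $f^n$, so it is a $Y$-path.

Put $r=2^j$. By Lemma \ref{separate}, $(V^{(j)},\B)$ is $(R,L)$-separating for some $R$ and some $L\geq2r$. By $(*)$, distinct clean paths of length $r$ issuing from one vertex end in edges with distinct walls. So at most $|Y|\leq rn_0|f|$ of them are $Y$-paths. This is at most $\kappa^r$ when $j$ is large.
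\end{proof}

\subsection{Thin sets that carry dense graphs.}

The second kind of thin set is random. Thinness is a condition at every vertex, and $\Phi/N(V^{(j)})$ is too large for a union bound. We therefore first compress the walls into colours that exhibit few patterns.

\begin{lem}\label{colour}
Let $(V,\B)$ be $(R,L)$-separating. There is a constant $C$ such that for each $r\geq1$ there is a colouring $\chi$ of the edges of $\T$ with the following properties:
\begin{enumerate}
\item The colour $\chi(e)$ determines the wall of $e$ in $V$, and is determined by the wall of $e$ in $V^{(2r)}$.
\item The edges of an admissible path of length at most $2r$ have pairwise distinct colours.
\item As $g$ ranges over $\Phi$, there are at most $\exp(Cr^3)$ distinct colourings $e\mapsto\chi(ge)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $m=2r$. Let $k$ be a field of characteristic $2$ with $m^2|V|^m<|k|\leq2m^2|V|^m$. Let $U$ be the $k$-vector space with basis $b_{j,v}$, where $0\leq j\leq m$ and $v\in V$. We will choose scalars $t_{j,v}\in k$, for $1\leq j\leq m$ and $v\in V$, in the proof of part $(2)$. Define $E_v\in\mathrm{End}(U)$ by
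$$E_vb_{j-1,u}=\begin{cases}t_{j,v}\,b_{j,v}&\text{if }u\not\sim v,\\0&\text{if }u\sim v,\end{cases}\qquad\qquad E_vb_{m,u}=0.$$
Since $v\sim v$, the operator $\tau_v=1+E_v$ is an involution that fixes each $b_{j,v}$. If a path from $1$ to $g$ has walls $v_1,\dots,v_n$, we put $\omega(g)=\tau_{v_1}\cdots\tau_{v_n}$. For an edge $e$ with wall $v$ and endpoint $g$, we put
$$\chi_j(e)=\omega(g)\,b_{j,v},\qquad\qquad\chi=\chi_0.$$
This does not depend on the choice of path or of endpoint.

{\bf Part $(1)$}. The component of $\chi(e)$ in the span of the vectors $b_{0,u}$ is $b_{0,v}$, which determines $v$. We show by downward induction on $j$ that $\chi_j(e)$ is determined by the wall of $e$ in $V^{(m-j)}$. This holds for $j=m$, since $\chi_m(e)=b_{m,v}$. Let $e_1,\dots,e_n$ be a path from $1$ to $g$, with walls $v_1,\dots,v_n$. From $\omega(g)=1+\sum_i\tau_{v_1}\cdots\tau_{v_{i-1}}E_{v_i}$ we obtain
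$$\chi_{j-1}(e)=b_{j-1,v}+\sum_{i:\ v_i\not\sim v}t_{j,v_i}\,\chi_j(e_i).$$
By the inductive hypothesis, and since $k$ has characteristic $2$, the sum is determined by $v$ and by the vector $\bar c(g)$ of the wall system $V^{(m-j)}$. It involves only those coordinates of this vector that lie over walls $u\not\sim v$. None of these commutes with the wall of $e$ in $V^{(m-j)}$. So $\chi_{j-1}(e)$ is determined by the wall of $e$ in $V^{(m-j+1)}$.

{\bf Part $(2)$}. Let $e_0,\dots,e_n$ be an admissible path with $1\leq n<m$ and with walls $v_0,\dots,v_n$. We must arrange that $\chi(e_0)\neq\chi(e_n)$. By part $(1)$ we may assume that $v_0=v_n=v$, so that $n>L$. Then $\chi(e_0)=\chi(e_n)$ if and only if
\begin{equation}\label{fixed}
\tau_{v_1}\cdots\tau_{v_{n-1}}b_{0,v}=b_{0,v}.
\end{equation}
A \emph{chain of length $q$} is a sequence $n=i_0>i_1>\dots>i_q\geq1$ in which consecutive indices carry non-commuting walls. The left side of \eqref{fixed} is the sum, over all chains, of the terms
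$$t_{1,v_{i_1}}t_{2,v_{i_2}}\cdots t_{q,v_{i_q}}\,b_{q,v_{i_q}}.$$
The sequence $n>n-R$ is a chain, so the maximal length $q$ of a chain satisfies $1\leq q<m$.

We claim that distinct chains $(i_j)$ and $(i'_j)$ of length $q$ give distinct monomials in the variables $t_{j,u}$. Otherwise $v_{i_j}=v_{i'_j}$ for all $j$, and after exchanging the chains if necessary, $i_j<i'_j$ for some $j$. Then $i'_j-i_j>L$. The index $l=i_j+R$ lies strictly between $i_j$ and $i'_j$, and $v_l$ does not commute with $v_{i_j}=v_{i'_j}$. Hence
$$i'_0>\dots>i'_j>l>i_j>\dots>i_q$$
is a chain of length $q+2$, a contradiction.

So \eqref{fixed} forces the vanishing of a nonzero polynomial of degree less than $m$ in the $t_{j,u}$, which depends only on the sequence $(v_0,\dots,v_n)$. There are at most $m|V|^m$ such sequences. We apply part $(3)$ of Lemma \ref{standard} to the product of these polynomials, and choose the scalars so that none of them vanishes.

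{\bf Part $(3)$}. If a path from $1$ to $h$ has walls $v_1,\dots,v_n$, then $\omega(gh)=\omega(g)\tau_{gv_1}\cdots\tau_{gv_n}$. So the colouring $e\mapsto\chi(ge)$ is determined by the matrix $\omega(g)$ and the permutation of $V$ induced by $g$. The number of possibilities is at most $|V|!\,|k|^{(m+1)^2|V|^2}$, which is at most $\exp(Cr^3)$ for a constant $C$ depending only on $|V|$.
\end{proof}

\begin{prop}\label{dense}
Let $(V,\B)$ be a stage and let $n\geq1$. There are $j\geq0$, a thin set $Y\subseteq V^{(j)}$ and a connected subgraph $\Gamma$ of $\T/N(V^{(j)})$ with the following properties. The graph $\Gamma$ contains the vertex $1$, has density at least $2$ and girth at least $n$, and all its edges have their walls in $Y$.
\end{prop}

\begin{proof}
Let $(V,\B)$ be $(R,L)$-separating. Let $r\geq n$ be large, let $\chi$ be the colouring of Lemma \ref{colour}, and put $V'=V^{(2r)}$ and $X=\Phi/N(V')$. Declare each colour \emph{open} with probability $p$, independently of the others. An edge is open if its colour is open, and a path is open if all its edges are. Let $Y\subseteq V'$ be the set of walls of open edges. By part $(1)$ of Lemma \ref{colour}, an edge is open if and only if its wall is in $Y$. In particular, the set of open edges is $N(V')$-invariant.

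{\bf Thinness}. Fix a vertex $g$, and let $\nu_i$ be the number of open clean paths of length $i$ issuing from $g$. The clean paths of length at most $r$ issuing from $g$ form a tree. By $(*)$ and part $(2)$ of Lemma \ref{colour}, its edges have distinct colours, so they are open independently. Put $z_i=r^412^i$, and note that $\nu_0\leq z_0$. Let $i<r$, and condition on an outcome for the first $i$ levels of the tree in which $\nu_i\leq z_i$. Then $\nu_{i+1}$ is stochastically dominated by a binomial variable with mean $2dpz_i=6z_i$. By Lemma \ref{standard}, it exceeds $z_{i+1}$ with probability at most $\exp(-2r^4)$. For large $r$ we have $z_r\leq\kappa^r$, and hence
$$\mathbf{P}(\nu_r>\kappa^r)\leq r\exp(-2r^4).$$
This event depends on $g$ only through the colouring $e\mapsto\chi(ge)$. By part $(3)$ of Lemma \ref{colour}, the probability that $Y$ is not thin is at most $r\exp(Cr^3-2r^4)$. This is less than $1/(2d)$ for large $r$.

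{\bf Density}. Call an edge \emph{spoiled} if it lies on an open path whose label is in $\B$. Let $\Omega$ be the subgraph of $\T/N(V')$ with vertex set $X$ whose edges are the images of the open unspoiled edges. The expected number of open edges in $\T/N(V')$ is $dp|X|=3|X|$. A path with label $b\in\B$ has distinct walls in $V$, and hence distinct colours, so it is open with probability $p^{|b|}$. Thus the expected number of spoiled edges in $\T/N(V')$ is at most $\wt(\B)|X|<|X|/2$. The density of $\Omega$ therefore has expectation greater than $5/2$. Since it never exceeds $d$, it is at least $2$ with probability at least $1/(2d)$.

We may now fix an outcome in which $Y$ is thin and $\Omega$ has density at least $2$. Some component $\Gamma$ of $\Omega$ has density at least $2$.

{\bf Girth}. A cycle of length $q$ in $\Gamma$ lifts to a bi-infinite reduced path in $\T$. This path is open and has no spoiled edge, so it is clean. Any two of its edges that are $q$ steps apart have the same wall in $V'$. Since $(V',\B)$ is $(R,2^{2r}L)$-separating, we get $q>2^{2r}L\geq n$.

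Finally, we translate $Y$ and $\Gamma$ by a common element of $\Phi$ so that $\Gamma$ contains $1$.
\end{proof}

\subsection{The tower.}

\begin{proof}[Proof of Theorem \ref{main}]
Enumerate $\Phi$ as $f_1,f_2,\dots$ and begin with the stage $(V_0,\emptyset)$. For $n=1,2,\dots$ we perform two steps, each of which replaces the current stage by a new one.
\begin{enumerate}[label=(\alph*)]
\item Apply Lemma \ref{cyclic} to $f_n$, and then apply Proposition \ref{fill} to the resulting thin set.
\item Apply Proposition \ref{dense} with girth $n$, and then apply Proposition \ref{fill} to the resulting thin set.
\end{enumerate}
The covers taken in these steps form a tower. Each step asks for finite data, including the integers $R,L,r$ that witness separation and thinness. The conditions on these data can be checked by finite computations in the finite groups $\Phi/N(V)$. So exhaustive search yields a computable tower.

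{\bf Torsion}. Let $V^*$ and $Z$ be produced by step (a) for $f_n$. Some positive power $g$ of $f_n$ lies in $N(V^*)$ and is joined to $1$ by a $Z$-path. The elements of $Z$ are commuting involutions in $W(V^*)$, so $g^2\in J(V^*)$. By Proposition \ref{first}, $g^2\in N_\infty$. Hence $f_n$ has finite order in $P$.

{\bf Non-exactness}. Let $N$ be a normal subgroup of $\Phi$ with $K_\infty\leq N\leq N_\infty$. Consider step (b) for a given $n$. Let $Y\subseteq V'$ and $\Gamma\subseteq\T/N(V')$ be the output of Proposition \ref{dense}, and let $V^*$ and $Z$ be the output of Proposition \ref{fill}. Let $\widetilde\Gamma$ be the component containing $1$ of the preimage of $\Gamma$ in $\T$, and let $H$ be its stabilizer in $N(V')$. Then $\Gamma=\widetilde\Gamma/H$.

The subgroup $H_0=H\cap N(V^*)$ has finite index in $H$. For $h\in H_0$, the geodesic from $1$ to $h$ lies in $\widetilde\Gamma$. It is therefore a $Y$-path, and hence a $Z$-path. So the homomorphism $a:H_0\to A(V^*)$ takes values in the abelian subgroup generated by $Z$. Its kernel lies in $K(V^*)\leq N$. It follows that $H/(H\cap N)$ is virtually abelian.

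Since $N\leq N(V')$, an element of $N$ that maps some vertex of $\widetilde\Gamma$ into $\widetilde\Gamma$ belongs to $H$. So the image of $\widetilde\Gamma$ in $\T/N$ is a copy of $\widetilde\Gamma/(H\cap N)$. This is a regular cover of $\Gamma$ with deck group $H/(H\cap N)$, and it has girth at least $n$. By part $(1)$ of Lemma \ref{standard}, it contains a finite subgraph of density at least $3/2$. Since $n$ is arbitrary, Lemma \ref{girth} shows that $\Phi/N$ is not exact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take the tower of Theorem \ref{main} and put $A=N_\infty/M_\infty$. By Proposition \ref{first}, $A$ is torsion-free abelian and $(1)$ holds. The group $P$ is torsion and residually a finite $2$-group, which gives $(2)$. Theorem \ref{main} applied to $N=M_\infty$ and to $N=N_\infty$ gives $(3)$.
\end{proof}

\end{document}
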